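\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\id}{\mathrm{id}}
\newcommand{\step}[2]{\medskip\noindent{\bf Step #1.} {\em #2}\par\smallskip}

\title{The Caccetta--H\"aggkvist Conjecture for Large Girth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
A digraph is $k$-free if all its directed cycles are longer than $k$. Caccetta and H\"aggkvist conjectured that a $k$-free digraph with minimum out-degree $\delta$ has at least $k\delta+1$ vertices. We prove this for every $\delta$ and every $k$ larger than an absolute constant. We deduce it from a sharp lower bound on the number of non-edges in such a digraph.
\end{abstract}

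\section{Introduction}

Digraphs here are finite and have no loops or parallel edges. A digraph $G$ is {\em $k$-free} if all its directed cycles are longer than $k$. We write $e(G)$ for its number of edges and $\gamma(G)$ for its number of {\em non-edges}, that is, unordered pairs of distinct non-adjacent vertices. The distance from $u$ to $v$ is $d(u,v)$. We put $B_t(v)=\{z:d(v,z)\le t\}$ and $B^-_t(v)=\{z:d(z,v)\le t\}$, and $B_t(A)=\bigcup_{v\in A}B_t(v)$. A ball {\em inside} a set $S$ is a ball of the subgraph induced on $S$. A {\em blow-up} replaces each vertex by a stable set of copies. Rational vertex weights are shorthand for a blow-up. Finally, $x_+=\max(x,0)$.

Caccetta and H\"aggkvist \cite{CH} conjectured in 1978 that an $n$-vertex digraph with minimum out-degree $\delta\ge1$ has a directed cycle of length at most $\lceil n/\delta\rceil$. The regular case had been proposed by Behzad, Chartrand and Wall \cite{BCW}. The conjecture holds for vertex-transitive digraphs \cite{Ham} and when $n\ge2\delta^2-3\delta+1$ \cite{Shen00}. For general digraphs, Chv\'atal and Szemer\'edi \cite{CS} found a cycle of length at most $n/\delta+2500$. Nishimura \cite{Nish} lowered the constant to $304$, and Shen \cite{Shen02} to $73$.

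Much of the other work concerns $3$-free digraphs; see the survey \cite{Sul}. Bondy \cite{Bondy} and Seymour and Sullivan \cite{SS} approached them by counting small subgraphs, and Hladk\'y, Kr\'al' and Norin \cite{HKN} proved $\delta<0.3465n$. The second neighborhood conjecture, recently proved \cite{OAI,BCCT}, settles this case when the in-degrees are also at least $\delta$.

Our first result is the conjecture itself whenever $n/\delta$ exceeds an absolute constant.

\begin{thm}\label{main}
There is $k_0$ such that for all $k\ge k_0$, every $k$-free digraph with minimum out-degree $\delta$ has at least $k\delta+1$ vertices.
\end{thm}

In the notation of \cite{SS}, this gives $\alpha_k=1/k$ for all $k\ge k_0$. To our knowledge, $\alpha_k$ had not been determined for any $k\ge3$. We do not compute $k_0$, and the proof does not reach small $k$ such as $k=3$. Theorem \ref{main} follows from our second result.

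\begin{thm}\label{nonedges}
For $k\ge k_0$, every $k$-free digraph $G$ with $n$ vertices and minimum out-degree $\delta\ge1$ satisfies
\[
\gamma(G)\ge\frac{k(k-2)}2\cdot\frac{n}{n-1}\,\delta^2 .
\]
\end{thm}

Both bounds are attained by the digraph on $\Z_{k\delta+1}$ in which each vertex is joined to the next $\delta$ vertices. They are also attained by lexicographic products of such digraphs (compare \cite{Bondy,Raz}).

We actually prove a local version. Let $\Gamma(G)=|V(G)|^2-2e(G)$. For $2$-free $G$ this counts the ordered non-adjacent pairs, including the pairs $(v,v)$. Fix a sufficiently small rational $\varepsilon>0$. For $\delta>0$, call $(G,\delta)$ {\em admissible} if $G$ is $k$-free, $|V(G)|\le(1+\varepsilon)k\delta$, and there is a nonempty $Y\subseteq V(G)$ such that
\begin{itemize}
\item the subgraph induced on $Y$ has minimum out-degree at least $(1-\varepsilon)\delta$, and
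\item every vertex at distance less than $k/100$ from $Y$ has out-degree at least $\delta$.
\end{itemize}
Let $c_k$ be the infimum of $\Gamma(G)/\delta^2$ over admissible pairs.

\begin{thm}\label{local}
For all sufficiently large $k$, $c_k\ge k(k-2)$.
\end{thm}

Here is the idea. If a ball grows by only $\delta-\eta$ in one step, then each of its vertices has $\eta$ out-neighbors in it. This produces about $c_k\eta^2$ non-adjacent pairs at the front of the ball (Section \ref{s:low}). An inequality for monotone maps (Section \ref{s:maps}) shows that $k(k-2)\eta^2$ such pairs would pay exactly for the lost growth. Sections \ref{s:rough} and \ref{s:fine} show that a counterexample is close to a circular digraph, which allows the inequality to be applied in Section \ref{s:count}. The outcome is that a positive defect $k(k-2)-c_k$ is at most $O(1/k)$ times itself.

The only outside result we use is Shen's additive bound, and any absolute constant would serve in place of $73$. The device of redirecting edges to a fixed out-neighborhood comes from \cite{CS}. Relating slow growth to dense subdigraphs goes back to \cite{CH,Ham}, and the greedy paths of Section \ref{s:count} resemble Razborov's critical edges \cite{Raz}.

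\section{Balls in $k$-free Digraphs}

We argue along a sequence of values of $k$ tending to infinity, and constants may depend on the sequence. The symbol $o(x)$ always denotes a power saving: a quantity that is $O(\omega^cx)$ for a constant $c>0$. Here $\omega=1/k$, except in one case of Section \ref{s:fine}, from which point on $\omega$ is a larger quantity that still tends to $0$. We omit rounding where it has no effect.

\begin{thm}[Shen \cite{Shen02}]\label{shen}
A digraph with $n$ vertices and minimum out-degree at least $d>0$ has a directed cycle of length at most $n/d+73$.
\end{thm}

In the rest of this section the digraph is $k$-free.

\begin{lemma}\label{ball}
If $t\le k$ and every vertex of $B_{t-1}(v)$ has out-degree at least $d$, then $|B_t(v)|\ge(t-73)d$.
\end{lemma}
\begin{proof}
Take the subgraph induced on $B_t(v)$, and join each vertex at distance $t$ from $v$ to all of $N^+(v)$. The result has minimum out-degree at least $d$ and no cycle shorter than $t$. Apply Theorem \ref{shen}.
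\end{proof}

\begin{lemma}\label{hubs}
Suppose that $t\le k$, every vertex of $B_{t-1}(v)$ has out-degree at least $\eta>0$, and $|B_t(v)|\le k^{1.1}\eta$. Then at least $(t-O(\sqrt k))\eta$ vertices of $B_{t-1}(v)$ have out-degree at most $k^{2/3}\lceil\eta\rceil$.
\end{lemma}
\begin{proof}
We may take $\eta$ to be an integer. Let $\Lambda$ be the set of these vertices, and let $H$ be the digraph in the previous proof. Greedily choose $O(\sqrt k)$ {\em hubs} so that all but $\eta/k$ of the vertices $y$ of $H-\Lambda$ have a hub $z(y)$ as an out-neighbor. One hub serves all vertices at distance $t$, and each further hub can serve a proportion $k^{2/3-1.1}$ of those remaining.

Form a digraph on $\Lambda$ together with $\eta$ new copies of each hub. Join a vertex $x\in\Lambda$, or a copy of a hub $x$, to $N_H^+(x)\cap\Lambda$ and to all copies of $z(y)$ for $y\in N_H^+(x)$. Its minimum out-degree is at least $\eta-\eta/k$. A shortest cycle uses at most one copy of each hub, so it gives a closed walk in $H$ that is longer by $O(\sqrt k)$. Apply Theorem \ref{shen}.
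\end{proof}

\begin{lemma}\label{tour}
If every vertex of a set $A$ reaches all but $q$ vertices of $A$ within $k/2$ steps, then $|A|\le2q+1$.
\end{lemma}
\begin{proof}
No two vertices reach each other within $k/2$ steps.
\end{proof}

In the next lemma, $\approx$, $\gtrsim$ and ``most'' allow errors of $\varepsilon'k\eta$. The error in the conclusion tends to $0$ with the error in the hypothesis.

\begin{lemma}\label{regular}
Suppose that $|\Lambda|\approx k\eta$ and most $v\in\Lambda$ satisfy $|B_t(v)\cap\Lambda|\gtrsim t\eta$ for all $t\le k$. Then most $v\in\Lambda$ satisfy $|B_t(v)\cap\Lambda|\approx|B_t^-(v)\cap\Lambda|\approx t\eta$ for all $t\le k$.
\end{lemma}
\begin{proof}
Since $B^-_t(v)\cap B_{k-t}(v)=\{v\}$, most $v$ satisfy $|B^-_t(v)\cap\Lambda|\lesssim t\eta$. The two sizes have the same sum over $v\in\Lambda$. Apply Markov's inequality on a bounded grid of values of $t$, and use monotonicity in $t$.
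\end{proof}

In an admissible pair, Lemma \ref{ball} shows that $|Y|\ge(1-2\varepsilon)k\delta$ and that each vertex of $Y$ has in-degree at most $3\varepsilon k\delta$. Hence
\begin{equation}\label{crude}
c_k\ge0.9k^2 .
\end{equation}

\section{Iterating Monotone Maps}\label{s:maps}

A {\em spike} $(x_c,h_c)$ is the function on $\R$ that equals $(h_c-3(x_c-x)/k)_+$ for $x\le x_c$ and $0$ for $x>x_c$. Take a family of spikes that is invariant under translation by $n$, with finitely many in each period. Let $\varphi$ be their maximum, and put
\[
g(x)=x+\delta-\varphi(x),\qquad Q=\tfrac12\sum k^2h_c^2,
\]
summing over one period. The map $g$ is non-decreasing. If $\varphi(x)>0$, the {\em depth} of $x$ is $x_c-x$, where $c$ is a spike attaining the maximum at $x$. Otherwise the depth is $0$.

\begin{thm}\label{dyn}
Let $X_1\ge g$ be non-decreasing, with $X_1(v+n)=X_1(v)+n$, and let $X_{t+1}=g\circ X_t$. Put $U_t=\int_0^n(X_t(v)-v-t\delta)\,dv$ and $E=U_1-(1-2/k)Q$. Let $I_t$ be the integral over $[0,n]$ of the depth of $X_t(v)$. If $a+b=k$ and $0.4k\le a\le b$, then
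\[
U_a+U_b\ge\frac k{k-1}E+\frac{E_+^2}{12(Q+E_+)}+\frac1k\sum_{t<a}I_t ,
\]
where the middle term is $0$ if $E\le0$.
\end{thm}
\begin{proof}
Subtract $t\delta$ from $X_t$, and put $X_0=\id$. Then $X_{t+1}\ge X_t-\varphi_t(X_t)$ for translates $\varphi_t$ of $\varphi$, with equality for $t\ge1$. Integrals are over one period. The case $Q=0$ is immediate, so let $Q>0$.

\step1{For $t\le b$ there is a non-decreasing $\psi_t$ with $\int(\id-\psi_t)\le Q$ such that $X_t\ge Y_t:=(1-t/k)\id+(t/k)\psi_t$.}

Take $\psi_0=\id$. Given $Y_t$, let $v_c=\sup\{v:Y_t(v)\le x_c\}$ for each spike of $\varphi_t$, and put
\[
\rho(v)=\max_{c:\,v_c\ge v}(kh_c-(v_c-v))_+ .
\]
Then $\int\rho\le Q$, and $\id-\rho$ is non-decreasing. Since $Y_t$ increases at rate at least $1/3$, we have $\varphi_t(Y_t)\le\rho/k$. So $X_{t+1}\ge Y_t-\rho/k$, and we take $\psi_{t+1}=(t\psi_t+\id-\rho)/(t+1)$.

\step2{Put $Z_t=(kU_t+tQ)/(k-t)\ge0$. For $1\le t<b$,}
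\[
Z_{t+1}\ge Z_t+\frac{(\sqrt{Z_t}-\sqrt Q)_+^2}k+\Big(\frac3k-\frac1{k-t}\Big)I_t .
\]

Assign each $v$ with $\varphi_t(X_t(v))>0$ to the spike that defines the depth of $X_t(v)$. Let $\mu_c$ be the measure assigned to $c$. If $v$ is assigned to $c$, and measure $\mu$ to the right of $v$ is also assigned to $c$, then $Y_t(v)\le x_c-(1-t/k)\mu$. Integrating $X_t-Y_t$ gives
\[
U_t+tQ/k\ge(1-t/k)\sum\mu_c^2/2-I_t ,
\]
that is, $\sum\mu_c^2/2\le Z_t+kI_t/(k-t)$. For $0<\lambda\le1$ we have $k\sum\mu_ch_c\le\lambda\sum\mu_c^2/2+Q/\lambda$. Hence
\[
U_{t+1}=U_t-\sum\mu_ch_c+\frac3kI_t\ge U_t-\frac{\lambda Z_t+Q/\lambda}k+\Big(\frac3k-\frac1{k-t}\Big)I_t .
\]
Taking $\lambda=\min(1,\sqrt{Q/Z_t})$ proves Step 2.

\medskip
Thus $Z_t$ is non-decreasing. Also $Z_1=Q+kE/(k-1)$ and $U_a+U_b=(bZ_a+aZ_b)/k-Q\ge Z_a-Q$. Sum Step 2 over $t<a$, and use $(\sqrt{Q+E}-\sqrt Q)^2\ge E^2/(4(Q+E))$ for $E\ge0$.
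\end{proof}

We apply the theorem to digraphs whose vertex set has been unrolled periodically onto $\Z$, with period $n$. A {\em cut} is a subset $F$ of $\Z$ that contains all sufficiently small integers and no sufficiently large ones. Its size is $|F|=|F\cap(0,\infty)|-|\Z_{\le0}\setminus F|$. A periodic renumbering changes all sizes by the same constant, and we always shift the numbering to make this constant $0$.

Given numbers $X_1(v)$ for $v\in\Z$, we sort them and extend them to a step function, constant on each interval $(v-1,v]$. Then
\[
U_t=\sum_{v=1}^n(X_t(v)-v-t\delta)+n/2,
\]
and the sorting affects neither $U_t$ nor $I_t$.

\begin{lemma}\label{pairs}
Let $(A_v)$ and $(A'_v)$ be periodic families of cuts. Take sums and counts over one period.
\begin{enumerate}
\item[(a)] Suppose that $z\in A_v$ or $v\in A_z$ for all $v,z$. Then $\sum(|A_v|-v)$ is the number of {\em mutual} pairs, that is, pairs $v<z$ for which both hold.
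\item[(b)] The sum $\sum(|A_v|+|A'_v|-2v)$ is at most $n(n-1)$ plus the number of {\em conflicts}, that is, pairs $(v,z)$ with $z\in A_v$ and $v+n\in A'_z$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (a), a pair $v<z$ contributes $1_{z\in A_v}+1_{v\in A_z}-1$. In (b), the sum minus $n(n-1)$ equals $\sum_{(v,z)}(1_{z\in A_v}+1_{v+n\in A'_z}-1)$.
\end{proof}

\section{Non-edges at Vertices of Small Out-degree}\label{s:low}

This is the only section in which the definition of $c_k$ is used to find non-edges. Fix a constant $\varepsilon_1>0$ much smaller than $\varepsilon$.

\begin{thm}\label{low}
Let $P$ be an induced subgraph, with $M$ vertices, of a $k$-free digraph $G$. Suppose some vertices of $P$ are called {\em exits}, and each exit reaches all but $o(M)$ vertices of $P$ within $o(k)$ steps in $G$. Let $1\le d_0\le d_1\le\cdots$ be the out-degrees in $P$ of the non-exits. Let $\nu(v)$ count the vertices of $P$ not adjacent to $v$, including $v$. Then there are $h,R>0$ and a set $W$ of non-exits such that
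\begin{enumerate}
\item[(i)] $d_i-i\le(h-3i/k)_+$ for $0\le i<R$;
\item[(ii)] the vertices of $W$ have out-degree at most $R$ in $P$, and $\sum_{v\in W}\nu(v)\ge c_kh^2$;
\item[(iii)] $R\ge\varepsilon_1kh/2$, $kh\le1.01M$, and $kd_0\le M+o(M)$.
\end{enumerate}
\end{thm}
\begin{proof}
The circulant in the introduction shows that $c_k\le k^2$. Let $P_i$ be $P$ with its first $i$ non-exits deleted. Non-exits have out-degree at least $d_i-i$ in $P_i$.

By Lemma \ref{tour}, only $o(M)$ vertices reach an exit within $k/3$ steps in $P$. So for some $t\in[k/4,k/3]$, only $o(M/k)$ vertices are at distance exactly $t$ to the set of exits. Deleting all vertices at distance at most $t$ removes the exits and lowers the remaining out-degrees by $o(M/k)$. Theorem \ref{shen} now gives $k(d_i-i)\le M+o(M)$ for $i\le M/2$.

Let $\eta_J=\max_{i<J}(d_i-i)$, and take the least $J\ge1$ with $J\ge\varepsilon_1k\eta_J$. Put $\eta=\eta_J$ and $s=k\eta$, so that $J=\lceil\varepsilon_1s\rceil$. Choose $j<J$ to maximize $d_j-j+3j/k$. Let $h$ be this maximum, and let $\eta'=d_j-j$. Both $h$ and $\eta'$ lie within $4\varepsilon_1\eta$ of $\eta$, and the inequality in (i) holds for $i<J$. We will take $R=J$ or $R=0.4s$, so (iii) holds. By the minimality of $J$,
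\begin{equation}\label{early}
\text{for $1\le i\le J$ there is $i_1<i/2$ with } d_{i_1}-i_1>i/(2\varepsilon_1k).
\end{equation}

Next we choose a subgraph $P^-$ by deleting $o(s)$ vertices and lowering out-degrees by $o(\eta)$. We require that a vertex $v\in P^-$ for which $\nu(v)$ and the out-degree are $O(s)$ reaches no exit within $k/4$ steps in $P$, nor within $k-o(k)$ steps in $P^-$. If only $o(s)$ vertices reach an exit within $k/3$ steps, the deletion above does this. Otherwise $s=o(M)$, and we take $P^-=P$. Indeed, a vertex that reaches an exit within a suitable $k-o(k)$ steps has only $o(M)$ in-neighbors in $P$.

\step1{We may assume that (i) holds with $R=0.4s$.}

The non-exits with indices in $[J/2,J-\eta)$ have out-degree at most $J$. If they do not serve as $W$ with $R=J$, then one of them, say $v$, lies in $P^-$ and has $\nu(v)=O(s)$. Take $i_1$ from (\ref{early}) with $i=J$, and apply Lemma \ref{hubs} to $v$ in $P_{i_1}\cap P^-$. It gives $0.45s$ non-exits whose out-degree in $P$ is at most $i_1+o(s)\le J$. So $d_i\le J$ for $i\le0.4s$, which proves Step 1.

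\medskip
Let $R=0.4s$, let $W$ consist of all non-exits of out-degree at most $R$, and suppose that $\sum_W\nu(v)<c_kh^2$. Below, $\approx$ and ``most'' allow errors $\varepsilon's$, where $\varepsilon'\to0$ as $\varepsilon_1\to0$. Balls are taken in $P$ unless stated otherwise.

\step2{There is a set $V_0\subseteq W$ that carries an admissible pair with degree $\eta'$.}

Let $\Lambda\subseteq W$ be the set of non-exits in $P_j\cap P^-$ with out-degree at most $2J$ in $P$. Some vertex of $W$ in $P_j\cap P^-$ has $\nu\le3s$, so Lemma \ref{hubs} gives $|\Lambda|\gtrsim s$. As $\Lambda$ spans at most $2J|\Lambda|$ edges, our supposition implies that $|\Lambda|\approx s$ and that most $v\in\Lambda$ have $\approx0$ non-neighbors outside $\Lambda$. Such a $v$ has $|B_{k-1}(v)\setminus\Lambda|\approx0$. By Lemmas \ref{ball} and \ref{regular}, most of these vertices also satisfy
\[
|B_t(v)|\approx|B^-_t(v)\cap\Lambda|\approx t\eta\qquad(t<k).
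\]
Let $Y_0$ be the set of those that do, and let $U=B_{k/20}(Y_0)$. Then $U$ contains no exit.

If $z\in B_{k/20}(u)$ with $u\in Y_0$, then $z$ has no out-neighbor in $B^-_{0.9k}(u)$. So $z$ has at most $0.11s$ out-neighbors in $\Lambda$. Counting the non-edges between $\Lambda$ and $U\setminus\Lambda$ therefore gives $|U\setminus Y_0|\approx0$.

Let $Y$ be a ball around $Y_0$ in $P_j$, of radius less than $k/100$, chosen so that the next level is as small as possible. Then $Y$ has minimum out-degree at least $(1-\varepsilon/4)\eta$. Let $V_0$ be the ball of radius $\lceil k/100\rceil$ around $Y$ in $P_j$. Its vertices have all their out-neighbors in $U$, so $V_0\subseteq W$. Also $|V_0|\approx s$. This proves Step 2. Call a vertex of $V_0$ {\em inner} if its distance from $Y$ in $P_j$ is less than $k/100$.

\medskip
If $j=0$, then $h=\eta'$ and Step 2 is already a contradiction. So let $j>0$, and put $j'=6j/k$.

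\step3{Among the first $j$ non-exits there is a set $L$ of $\lceil j'\rceil$ vertices, each with an out-neighbor in $P_j$.}

Take $i_1$ from (\ref{early}) with $i=j$. If Step 3 fails, consider the vertices with indices in $[i_1,j)$ that have no out-neighbor in $P_j$. They induce a nonempty digraph of minimum out-degree at least $j/(2\varepsilon_1k)-j'$. It has at most $j$ vertices, contrary to Theorem \ref{shen}.

\step4{For $z\in L$, let $N_z$ be the set of out-neighbors in $P_j$ of the inner in-neighbors of $z$. Then $|N_z|\le0.3s$.}

Assume $N_z\ne\emptyset$. By Lemma \ref{ball}, an out-neighbor of $z$ in $P_j$ reaches some $y\in Y_0$ within $k/100$ steps. The set $A=Y_0\setminus B_{0.76k}(y)$ has size $\approx0.24s$. An inner in-neighbor $x$ of $z$ lies in $B_{k/50}(u)$ for some $u\in Y_0$, and $B^-_{0.2k}(u)$ is disjoint from $B_{0.76k}(y)$. Hence each vertex of $N_z$ lies in $B_{0.23k}(w)$ for $\gtrsim0.2s$ vertices $w\in A$. Each of these balls has size $\approx0.23s$, and Step 4 follows by double counting.

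\medskip
For each $z\in L$, increase the weight of every vertex of $N_z$ by $j'/(|L|\eta')$. An inner vertex with $i$ out-neighbors in $L$ has at least $\eta'+|L|-i$ out-neighbors in $P_j$. Its weighted out-degree in $V_0$ is therefore at least $\eta'+|L|-i+ij'/|L|\ge\eta'+j'$. Since $j'\le7\varepsilon_1\eta$, the weighted digraph on $V_0$ is admissible with degree $\eta'+j'$. The added weight is at most $0.31kj'$, so it raises $\Gamma$ by at most $0.7ksj'$. By (\ref{crude}),
\[
\sum_{v\in W}\nu(v)\ge\Gamma(V_0)\ge c_k(\eta'+j')^2-0.7k^2\eta j'\ge c_k(\eta'+j'/2)^2=c_kh^2,
\]
a contradiction.
\end{proof}

\section{The Rough Shape of a Counterexample}\label{s:rough}

From now until Theorem \ref{local} is proved, suppose that $\theta=k(k-2)-c_k$ is positive for infinitely many $k$. For each such $k$, fix an admissible pair with
\begin{equation}\label{choice}
\Gamma(G)\le(k(k-2)-\theta/2)\delta^2 .
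\end{equation}
After a blow-up, $\delta$ is an integer and $\delta\ge k^{10}$. In this section we place $G$ on a circle with an error of $O(1)$ steps (Theorem \ref{coarse}). Here $\varepsilon'$ denotes quantities that tend to $0$ with $\varepsilon$, and $\approx$ and ``most'' allow errors $\varepsilon'k\delta$. For sets, the error is the size of the symmetric difference.

\begin{lemma}\label{rough}
There are a set $T_0\subseteq Y$ containing most vertices and a map $\pi_0:T_0\to\R/k\Z$ with these properties. An arc of length $t$ contains $\approx t\delta$ vertices of $T_0$. If the arc from $u$ to $w$ has length $t\in[\varepsilon'k,k-\varepsilon'k]$, then $d(u,w)\le t+\varepsilon'k$. For all $u,w\in T_0$, the difference $\pi_0(w)-\pi_0(u)$ has a representative in $[-\varepsilon'k,d(u,w)+\varepsilon'k]$.
\end{lemma}
\begin{proof}
Work inside $Y$. By Lemmas \ref{ball} and \ref{regular}, most vertices $u$ are {\em regular}, meaning that $|B_t(u)|\approx|B^-_t(u)|\approx t\delta$ for all $t\le k$.

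Let $u$ be regular and $s\le k/2$. A vertex $w$ with $d(u,w)=j\le s$ reaches $\gtrsim(s-j)\delta$ vertices of $B_s(u)$ within $k/2$ steps. These bounds sum to about $|B_s(u)|^2/2$, and no two vertices reach each other so quickly. So the bound is nearly attained for most $w$. Let $s$ run over a fine grid, and take $s$ just above $j$. We see that $B_{k/2}(w)$ nearly avoids $B_j(u)$. Comparing sizes, most $w\in B_{k/2}(u)$ satisfy
\begin{equation}\label{shift}
B_t(w)\approx B_{j+t}(u)\setminus B_j(u)\qquad(t\le k/2).
\end{equation}

Fix a regular $u_0$, and put $\pi_0=d(u_0,\cdot)$. Choose a regular $u_1$, with $\pi_0(u_1)$ close to $k/2$, that satisfies (\ref{shift}) for $u_0$. Then $B_{k/2}(u_1)$ is nearly the complement of $B_{k/2}(u_0)$, so it meets $B^-_{\varepsilon'k}(u_0)$. Comparing sizes, $B_t(u_1)$ is nearly the arc of length $t$ starting at $u_1$, for all $t\le k$.

Now apply (\ref{shift}) to both $u_0$ and $u_1$. For most $w$ and all $t\le k/2$, the ball $B_t(w)$ is nearly the arc of length $t$ starting at $w$. By double counting, $B^-_t(w)$ is nearly the arc of length $t$ ending at $w$, again for most $w$. Let $T_0$ consist of the vertices with both properties. Intersecting an out-ball with an in-ball gives the upper bound on distances. That bound for $d(w,u)$, together with $k$-freeness, gives the last assertion for distances in $G$.
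\end{proof}

Put $\ell=\lfloor k/1000\rfloor$, and let the {\em height} of a vertex be its distance from $T_0$. Delete the vertices of height greater than $10\ell$, and call the remaining vertex set $V$. Inequality (\ref{choice}) still holds. So does Lemma \ref{rough}, since long walks can be made from short ones between vertices of $T_0$. Vertices of height less than $10\ell$ have out-degree at least $\delta$.

By Lemma \ref{ball}, a vertex of height at most $9\ell$ reaches $T_0$ within $\ell$ steps. Give it the position of a vertex it reaches in this way. A walk of length $t$ between two such vertices then changes position by an amount in $[-11\ell,t+11\ell]$. Also, every vertex has at most $0.03k\delta$ neighbors in $T_0$. Hence
\begin{equation}\label{delete}
\text{deleting $q\le\varepsilon'k\delta$ vertices lowers $\Gamma$ by at least $1.8k\delta q$.}
\end{equation}
Let $V_1$ be the set of vertices of height at most $5\ell$.

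\begin{lemma}\label{growth}
If $v\in V_1$ and $s\le t\le0.9k$, then $B_t(v)\setminus B_s(v)$ has at least $(t-s-O(1))\delta$ vertices in $V_1\cup B_{4\ell}(v)$.
\end{lemma}
\begin{proof}
Let $S=B_s(v)$. Let $w_0$ be the foremost vertex of $S\cap T_0$, or $w_0=v$ if there is none. Only $O(\varepsilon'k\delta)$ vertices of $S$ lie within distance $50\ell$ of $w_0$. So by Lemma \ref{ball}, each vertex of $S$ of height at most $9\ell$ and within distance $49\ell$ of $w_0$ reaches, in $\ell$ steps, a vertex of $S$ with $0.9\delta$ out-neighbors outside $S$. Let $N$ be such a set of out-neighbors, obtained from $w_0$ itself.

Let $L$ be the part of $B_{s+1}(v)\setminus S$ in $V_1\cup B_{4\ell}(v)$, and suppose that $|L|\le1.1\delta$. A vertex of $N$ that reaches $S$ within $\ell$ steps goes on to reach all but $0.2\delta$ vertices of $L$. By Lemma \ref{tour} there are at most $0.4\delta+1$ such vertices. For any other $u\in N$ and any $i\le\ell$, the ball $B_i(u)$ has at least $(i-73)\delta$ vertices, and they are all counted in $B_{s+1+i}(v)\setminus S$.

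Thus we either gain $1.1\delta$ in one step, or advance $\ell+1$ steps with a loss of $74\delta$. The second alternative is used $O(1)$ times.
\end{proof}

\begin{lemma}\label{size}
We have $|V|=k\delta+O(\delta)$ and $|V\setminus V_1|=O(\delta)$.
\end{lemma}
\begin{proof}
Put $n_1=|V_1|$ and $q=|V\setminus V_1|$. Each vertex lies in $B_{4\ell}(v)$ for at most $0.01k\delta$ vertices $v\in V_1$. For $a=\lfloor k/2\rfloor$, $k$-freeness gives
\[
\sum_{v\in V_1}\big(|B_a(v)\cap V_1|+|B_{k-a}(v)\cap V_1|\big)\le n_1^2+n_1 .
\]
Lemma \ref{growth} with $s=1$ now yields $\Gamma(V_1)\ge n_1(k-O(1))\delta-0.02k\delta q$. In particular, $n_1\ge(k-O(1))\delta-0.03q$. By (\ref{choice}) and (\ref{delete}), $k^2\delta^2\ge n_1(k-O(1))\delta+1.7k\delta q$. These two inequalities give the result.
\end{proof}

We now unroll the vertices of height at most $9\ell$, replacing each by a two-way infinite sequence of lifts. Vertices of greater height may be used in walks, but are omitted from all sets. For $t\le0.9k$, we lift $B_t(v)$ to the turn of the circle that starts $0.05k$ behind $v$. The bound on changes of position makes this consistent with concatenation of walks.

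\begin{thm}\label{coarse}
There are a constant $C$, a set $X\supseteq V\setminus V_1$ of size $O(\delta)$, and a real function $\pi$ on the lifts that increases by $k$ over each turn, with the following properties.
\begin{enumerate}
\item[(G1)] For $t\le k$, a $\pi$-interval of length $t$ contains $(t+O(1))\delta$ vertices.
\item[(G2)] Let $v\notin X$ and $z\in B_t(v)$. Then $\pi(z)\le\pi(v)+t+C$ if $t\le0.7k$, and $\pi(z)\ge\pi(v)-C$ if $t\le10\ell$.
\item[(G3)] If $v\notin X$ and $t\le0.7k$, then some $z\in B_t(v)\setminus X$ has $\pi(z)\ge\pi(v)+t-C$.
\item[(G4)] For each real $f$ there is a set $U_f$ between $\{\pi\ge f+C\}\setminus X$ and $\{\pi\ge f-C\}\setminus X$ with $B_{10\ell}(U_f)\subseteq U_f\cup X$.
\end{enumerate}
\end{thm}
\begin{proof}
Use the sum in the previous proof with $a=0.1k$. Together with Lemma \ref{growth}, it shows that $99\%$ of the vertices $v\in V_1$ have $|B_{0.9k}(v)|=(0.9k+O(1))\delta$. Choose a bounded number of them in $T_0$ as {\em anchors}, with gaps of at most $0.08k$. Every vertex is within distance $0.15k$ of an anchor.

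Fix an anchor $v$, and let $L_s$ be the set of vertices at distance $s$ from it. By Lemma \ref{growth}, any $t$ consecutive layers up to $0.9k$ contain $(t+O(1))\delta$ vertices. So for each $s$ there is $r\in[s-O(1),s]$ with $|L_r|\le1.1\delta$. Let $S=B_s(v)$, and let $w_0$ be as in Lemma \ref{growth}.

We claim that each $w\in S\cap V_1$ within distance $30\ell$ of $w_0$ reaches, in $3\ell+1$ steps, a vertex with $\delta-O(\delta/k)$ out-neighbors in $L_{s+1}$. If the ball of radius $\ell$ around $w$ inside $S$ avoids $B_{r-1}(v)\cap V_1$, then it has size $O(\delta)$, and Lemma \ref{ball} applies. Otherwise, use the proof of Lemma \ref{growth} for $B_{r-1}(v)$, whose foremost vertex in $T_0$ is within $\varepsilon'k$ of $w_0$ in position. It shows that $w$ reaches all but $0.2\delta$ vertices of $L_r$. It also shows that $0.49\delta$ vertices of $L_r\cap V_1$ do not reach $B_{r-1}(v)$ within $\ell$ steps. So $w$ reaches one of these, and the first case applies to it.

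Let $x$ be the vertex that the claim gives for $w_0$. Call $u\in L_{s+1}$ {\em bad} if $u\notin N^+(x)$, or if $u$ reaches $S\cap V_1$ within $20\ell$ steps. By the claim and Lemma \ref{tour}, at most $3(|L_{s+1}|-\delta)+O(\delta/k)$ vertices of $L_{s+1}$ are bad. Let $X$ consist of $V\setminus V_1$ and the vertices that are bad for some anchor. Then $|X|=O(\delta)$.

If $u\in L_s\setminus X$, with $s\le0.88k$, and $t\le20\ell$, then $B_t(u)$ differs from $L_s\cup\dots\cup L_{s+t}$ in $O(\delta)$ vertices. So for two nearby vertices outside $X$, the difference of their layer numbers is determined up to $O(1)$ by their balls, independently of the anchor. The layer numbers of two anchors therefore differ by a constant plus $O(1)$ on each overlap. They combine into a function $\pi$ outside $X$. Its period is $k+O(1)$ by Lemma \ref{size}, and we rescale the period to $k$.

This gives (G1), (G4), and (G2) for $z\notin X$, with horizons $0.72k$ and $20\ell$. It gives (G3) for $t\le20\ell$, and $O(1)$ iterations give (G3) in general.

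For $z\in X$, let $\pi(z)$ be the minimum of $\pi(v)+d(v,z)$ over $v\notin X$ with $d(v,z)\le0.7k$. The upper bound in (G2) is then immediate. The lower bound holds because, by Lemma \ref{ball}, $z$ reaches a vertex outside $X$ in $O(1)$ steps.
\end{proof}

\section{Fronts and Blocks}\label{s:fine}

We now reduce the error from $O(\delta)$ vertices to $o(\delta)$ vertices. Given a position function $p$, a {\em window} is the set of vertices with $p$ in an interval of length $O(\delta)$. The {\em class} $y$ is the set $\{p=y\}$. A set {\em covers} $y$ if it contains all but $o(\delta)$ vertices of $\{y<p\le y+\delta'\}$, with $\delta'$ as below.

\begin{thm}\label{frame}
Along a subsequence, there are numbers $n,m,\delta'$ with $|V|=n+o(\delta)$ and $n=k\delta'+m=k\delta+o(\delta)$, and a set $\Pi$, such that one of the following holds:
\begin{itemize}
\item (the {\em continuous case}) $m=0$ and $\Pi=\R$;
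\item (the {\em discrete case}) $\delta'=rm$ for a fixed integer $r\ge1$, $\Pi=m\Z$, and $\omega=1/k$.
\end{itemize}
Moreover, there are $t_0=o(k)$, a set $T$ of vertices of height at most $7\ell$, and a map $p$ from the lifts to $\Pi$ that increases by $n$ over each turn, with these properties.
\begin{enumerate}
\item[(P1)] $|\{p\le y\}|=y+o(\delta)$ for $y\in\Pi$, and each window has $o(\delta)$ vertices outside $T$.
\item[(P2)] For every $v$, all but $o(\delta)$ out-neighbors of $v$ have $p\le p(v)+\delta'+o(\delta)$.
\item[(P3)] Let $u\in T$ and $z\in B_t(u)$. Then $p(z)\le p(u)+t\delta'+o(\delta)$ if $t\le0.55k$, and $p(z)\ge p(u)-O(\delta)$ if $t\le0.9\ell$.
\item[(P4)] Let $v\in B_j(T)$ with $j\le\ell/2$, and let $t_0+2j\le t\le0.55k$. Then $B_t(v)$ covers every $y\in\Pi$ with $p(v)\le y\le p(v)+(t-1)\delta'$.
\item[(P5)] In the discrete case, for each $y\in\Pi$ there is $0\le s\le t_0$ such that $N^+(u)$ covers $p(u)$ for all but $o(\delta)$ vertices $u$ of class $y-s\delta'$.
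\end{enumerate}
\end{thm}

We need some definitions and four lemmas. Take constants $C\ll C'\ll K$, and put $\xi=k^{-0.01}$. A vertex is {\em tame} if it has height at most $7\ell$ and satisfies (G2) with $C'$, $0.65k$, $\ell$ in place of $C$, $0.7k$, $10\ell$. Vertices outside $X$ are tame. A tame vertex reaches a vertex outside $X$ in $O(1)$ steps, so it satisfies (G3) with a larger constant.

Let $V'$ be the set of vertices of height at most $9\ell$ and out-degree at most $K^2\delta$. Then $V\setminus V'\subseteq X$. Put $n=|V'|$. For tame $v$ and $K\le t\le0.64k$, the {\em front}
\[
F_t(v)=V'\cap\big(B_t(v)\cup\{\pi\le\pi(v)+t-K/2\}\big)
\]
is a cut. Its size is $|V'\cap\{\pi\le\pi(v)+t\}|+O(\delta)$. In this estimate, and in all estimates of the form $\pi=\pi(v)+t+O(1)$ below, the constant does not depend on $K$. Put $x(v)=|F_K(v)|-K\delta$. A vertex of $V'$ that is not tame is given the fronts of some tame vertex whose position $\pi$ differs from its own by $O(1)$.

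Let $S=B_t(v)$, and let $f$ be the maximum of $\pi$ on $S\setminus X$. The {\em candidates} of $F_t(v)$ are the vertices reachable inside $S$, within $\ell$ steps, from $S\cap U_{f-C}$. Candidates and their out-neighbors have $\pi=\pi(v)+t+O(1)$ and lie in $V'$. If $v\notin X$ and $t\le0.01k$, they are tame by (G2).

Let $\delta-\eta_t(v)$ be the largest number of out-neighbors outside $S$ that a candidate has, and call a candidate attaining it {\em best}. Lemma \ref{ball} gives
\begin{equation}\label{inc}
|F_{t+1}(v)|\ge|F_t(v)|+\delta-\eta_t(v),\qquad\eta_t(v)\le O(\delta/k).
\end{equation}
Put $\|F_t(v)\|=|F_{t+2K}(v)|-2K\delta$. A front $F=F_t(v)$ is {\em slow} if $\|F\|\le|F|+\xi\delta$. It is {\em flat} if, in addition, at most $\xi\delta$ vertices of $X$ have $\pi$ within $4K$ of $\pi(v)+t$. For each $v$, all but $O(1/\xi)$ of its fronts are flat.

We will often use the following consequence of Theorem \ref{shen}: a set $A$ of vertices of out-degree at least $\delta$ has $\delta-O(|A|/k)$ out-neighbors outside $A$.

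\begin{lemma}\label{fronts}
The following hold with errors $O(\xi\delta)$.
\begin{enumerate}
\item[(a)] $|\{u:x(u)\le y\}|\le y+q$, where $q$ counts the non-tame vertices with $|x(u)-y|\le2K\delta$.
\item[(b)] Any two fronts satisfy $|F\cup F'|\le\max(\|F\|,\|F'\|)$. In particular, slow fronts are nested.
\item[(c)] If $u\in F_t(v)$ is tame, then $x(u)\le\|F_t(v)\|$ and $|F_s(u)|\le\|F_{t+s}(v)\|$.
\item[(d)] Let $i\le k^{0.1}$ and $|F_{t+i}(v)|\le|F_t(v)|+i\delta+q$, where $q\ge|V\setminus V'|$ if $i>K$. If $A$ contains all but $q$ vertices of $F_{t+1}(v)\setminus F_t(v)$, then $B_{i-1}(A)$ contains all but $O(q)$ vertices of $F_{t+i}(v)\setminus F_t(v)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (b), put $S=F\cup F'$. Join $u\in S$ to $z\in S\setminus\{u\}$ whenever $z\in B_K(u)$. This auxiliary digraph is $\lfloor k/K\rfloor$-free. Start from a vertex of $S\setminus X$ whose position is within $O(1)$ of the maximum of $\pi$ on $S$. Its auxiliary ball of radius $\sqrt k$ has size $O(\delta)$. By Lemma \ref{ball}, some $u$ in that ball has $|B_K(u)\cap S|\le\xi\delta$. Hence $B_K(u)$ has $K\delta-O(\xi\delta)$ vertices in $V'\setminus S$. Say $u\in F=F_t(v)$. Then $u\in B_t(v)$, and $F_{t+K}(v)\supseteq S\cup B_K(u)$. This proves (b).

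For (a), apply the same argument to the tame vertices of $S=\{x\le y\}$, and use $F_K(u)\supseteq S\cup B_K(u)$.

For (c), note that $F_s(u)\subseteq F_{t+s}(v)\cup\{\pi\le\pi(v)+t+s+C'-K/2\}$. The front $F_{t+s+K}(v)$ contains this set. It also contains $K\delta-O(\delta/k)$ further vertices, namely out-neighbors of best candidates.

For (d), restrict $A$ to out-neighbors of a best candidate. If a vertex of $A$ reaches $B_t(v)$ within $i$ steps, then by Lemma \ref{ball} it reaches $\delta-O(\delta/k)$ vertices of $F_{t+1}(v)\setminus F_t(v)$ within $2\ell$ steps. By Lemma \ref{tour}, only $O(q+\xi\delta)$ vertices do so. Discard them. Now $B_{i-1}(A)$ avoids $F_t(v)$, lies in $B_{t+i}(v)$, and has $i\delta-O(q+\xi\delta)$ vertices. If $i\le K$, they all lie in $V'$.
\end{proof}

For a flat front $F=F_t(v)$, let $W(F)$ be the set of candidates outside $X$ that have at most $2\xi\delta$ out-neighbors in $B_t(v)$.

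\begin{lemma}\label{block}
With errors $O(\xi\delta)$, we have $|W(F)|\ge k\eta_t(v)$, and each $y\in W(F)$ has out-degree $\delta$, $|B_K(y)\setminus F|\ge K\delta$ and $x(y)=|F|$. Moreover, no slow front has size between $|F|-|W(F)|+O(\xi\delta)$ and $|F|-O(\xi\delta)$.
\end{lemma}
\begin{proof}
Every candidate has at least $\eta_t(v)$ out-neighbors in $B_t(v)$. By (G4), the candidates outside $U_{f-C}$ lie in $X$, so some distance level among them has at most $\xi\delta/\ell$ vertices. The earlier levels induce a digraph with $O(\delta)$ vertices and minimum out-degree at least $\eta_t(v)-\xi\delta/\ell$. Lemma \ref{hubs} gives the bound on $|W(F)|$.

The assertions about $y$ follow from slowness and Lemma \ref{fronts}(c),(d). By (c), a slow front of size less than $|F|-O(\xi\delta)$ avoids $W(F)$. By (b), it is nearly contained in $F$. This proves the last assertion.
\end{proof}

Consider the sets $W(F)$ of size at least $\sqrt\xi\,\delta$. Choose greedily, largest first, a maximal periodic family of disjoint ones. Call these {\em blocks}, and call $|F|$ the {\em position} of the block $W(F)$. Blocks have size $O(\delta)$. By Lemma \ref{block}, for every tame $v$,
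\begin{equation}\label{drift}
\eta_t(v)\le w_t/k+\beta_t,\qquad\beta_t\ge0,\qquad\sum_t\beta_t=O(\sqrt\xi\,\delta).
\end{equation}
Here $w_t$ is either $0$ or the size of a block whose position is $|F_t(v)|+O(\xi\delta)$.

\begin{lemma}\label{macro}
We have $n=k\delta+o(\delta)$ and $|V\setminus V'|=o(\delta)$. If $V'$ is numbered in order of $x$, and $a+b=k$ with $0.4k\le a\le b$, then
\begin{equation}\label{avg}
\sum_{v=1}^n\big(|F_a(v)|+|F_b(v)|-2v-k\delta\big)\le o(n\delta).
\end{equation}
\end{lemma}
\begin{proof}
Put $\Delta=n-k\delta=O(\delta)$ and $e=e(V')-n\delta\ge-o(n\delta)$. Take a large constant $C_1$, and let $w^*=C_1\sqrt\xi\,\delta$. Give a block of size $w$ at position $y$ the spike $(y+w^*-(K-1)\delta,\,(w+6w^*)/k)$. Then $Q=\frac12\sum w^2+o(n\delta)=O(n\delta)$.

Put $X_1(v)=\delta+\max(v,\,x(v)+C_1\xi\delta)$. By Lemma \ref{fronts}(a), the second term is the larger for all but $o(n)$ vertices. For those vertices, (\ref{inc}), (\ref{drift}) and the monotonicity of $g$ give $|F_t(v)|\ge X_t(v)-o(\delta)$. The margin $w^*$ absorbs the accumulated errors $\beta_t$. For the other vertices the error is $O(\delta)$.

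By (G2), a conflict between the families $F_a$ and $F_b$ at two tame vertices would give a closed walk of length at most $k$. The other vertices are in $O(\delta^2)$ conflicts. By Lemma \ref{pairs}(b), the sum in (\ref{avg}), and hence also $U_a+U_b$, is at most $n\Delta+o(n\delta)$.

In the family $F_K$, two vertices of one block form a mutual pair. So do $v$ and $z$ whenever $v\notin X$ and $z\in B_K(v)$. If $v\notin X$ has out-degree $d$, then $B_K(v)$ has $d+(K-1)\delta-o(\delta)$ vertices outside the block of $v$, if there is one. Lemma \ref{pairs}(a) gives $U_1\ge e+Q-o(n\delta)$. So $E\ge e-o(n\delta)$ in Theorem \ref{dyn}.

On the other hand, $\Gamma(V')=k(k-2)\delta^2+2(k-1)\delta\Delta+\Delta^2-2e$. So (\ref{choice}) and (\ref{delete}) give $n\Delta\le e-n|V\setminus V'|/2+o(n\delta)$. Theorem \ref{dyn} now forces $E$, $e$, $n\Delta$ and $n|V\setminus V'|$ to be $o(n\delta)$.
\end{proof}

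Let $m^*$ be the size of the $\lceil\sqrt k\rceil$-th largest block in a period, or $0$ if there are fewer blocks. Pass to a subsequence on which $m^*/\delta$ either tends to $0$ or is bounded below. These are the continuous and discrete cases. In the continuous case, put $\omega=1/k+m^*/\delta$.

For the moment let $\delta'=\delta-m^*/k$. Changing $\delta'$ by $o(\delta/k)$ will affect nothing. By (\ref{inc}) and (\ref{drift}), every tame $v$ satisfies
\begin{equation}\label{speed}
|F_t(v)|-|F_s(v)|\ge\sum_{i=s}^{t-1}(\delta-\eta_i(v))\ge(t-s)\delta'-o(\delta).
\end{equation}
Call $v\notin X$ {\em steady} if $|F_t(v)|=x(v)+t\delta'+o(\delta)$ for $K\le t\le0.57k$.

\begin{lemma}\label{steady}
After translating sizes, we can choose $m,\delta',\Pi$ as in Theorem \ref{frame} so that the following holds. For each $y\in\Pi$ there are a steady vertex $v_y$ and a time $t_y=o(k)$ with $|F_{t_y}(v_y)|=y+o(\delta)$. In the discrete case, all but $o(k)$ points of $\Pi$ in a period are within $o(\delta)$ of the position of a block of size $m+o(\delta)$.
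\end{lemma}
\begin{proof}
In the continuous case, apply (\ref{avg}) with $b=0.58k$. By (\ref{speed}) and Lemma \ref{fronts}(a), all but $o(n)$ vertices $v$ are steady with $x(v)=v+o(\delta)$. So for some $t=o(k)$ with $t\ge K$, one of them is within $o(\delta)$ of $y-t\delta'$. We take $\delta'=n/k$.

In the discrete case, call a block {\em full} if its size is at least $m^*-o(\delta)$.

\step1{All but $O(\xi^{-3/2})$ full blocks in a period contain a steady vertex.}

Let $W$ be full, with position $y$, and let $0.58k\le t\le0.59k$. For all but $O(1/\xi)$ values of $t$, the front $F_t(u)$ is flat for $90\%$ of the vertices $u\in W$. Let $F$ be the smallest of these flat fronts. Let $Z$ be the set of tame $z\in F$ with $x(z)\ge|F|-\sqrt\xi\,\delta$. By Lemma \ref{fronts}(a), $|Z|\ge\sqrt\xi\,\delta/2$. By (b), each of the vertices $u$ above reaches all but $O(\xi\delta)$ vertices of $Z$ within $t$ steps.

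Call $t$ {\em good} if, moreover, $F_{k-t}(z)$ is slow for $90\%$ of the vertices $z\in Z$. Only $O(n/\xi)$ fronts in a period are not slow, and each is relevant to $O(1)$ pairs $(W,t)$. So all but $O(\xi^{-3/2})$ full blocks have a good $t$.

Take a good $t$. Suppose that all the slow fronts $F_{k-t}(z)$ have size more than $y+n-|W|+O(\xi\delta)$. By Lemmas \ref{block} and \ref{fronts}(b), each of them contains nearly all of the next lift of $W$. Some pair $u,z$ then lies on a closed walk of length at most $k$, which is impossible.

So one of these fronts has size at most $y+n-m^*+o(\delta)=y+k\delta'+o(\delta)$. By (\ref{speed}), $|F|\le y+t\delta'+o(\delta)$. Hence the vertex $u$ with $F=F_t(u)$ is steady.

\step2{The positions of the full blocks form a lattice.}

There are at least $\sqrt k$ full blocks, so there is a steady vertex. Translate sizes so that it has $x=0$. By (\ref{drift}), all but $o(k)$ fronts of a steady vertex have the positions of blocks of size $m^*+o(\delta)$. By Step 1, we can restart from steady vertices in nearly all of these blocks.

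A bounded number of restarts reaches any bounded number of turns. So for every $j=O(k)$ beyond an initial $o(k)$, the point $j\delta'$ has a steady front of the required kind. All but $o(k)$ of these points are positions of blocks of size $m^*+o(\delta)$.

Since $k\delta'=n-m^*+o(\delta)$, the same holds for the points $j\delta'-im^*$ with $i$ bounded. By the last assertion of Lemma \ref{block}, two such block positions are either $o(\delta)$ apart or at least $m^*-o(\delta)$ apart. Hence $\delta=rm^*+o(\delta)$ for an integer $r\ge1$, which is constant along a subsequence. Put $m=n/(kr+1)=m^*+o(\delta)$, and replace $\delta'$ by $rm$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{frame}]
For a steady vertex, both inequalities in (\ref{speed}) are tight up to $o(\delta)$. So all but $o(\delta)$ vertices of $F_{0.01k}(v)\setminus F_K(v)$ are out-neighbors of best candidates, and are therefore tame. A bounded number of these sets cover $V'$. Thus only $o(\delta)$ vertices are not tame.

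In the continuous case, put $p(v)=x(v)$ for tame $v$. In the discrete case, Lemmas \ref{block} and \ref{steady} show that $|F_t(v)|$ is within $o(\delta)$ of $\Pi$ for some $t=o(k)$. Define $p(v)\in\Pi$ by $|F_t(v)|=p(v)+t\delta'+o(\delta)$ for this $t$. In both cases $x(v)\le p(v)+o(\delta)$, and for a suitable $t_0=o(k)$,
\begin{equation}\label{ontime}
|F_t(v)|\ge p(v)+t\delta'-o(\delta)\qquad(t\ge t_0/2).
\end{equation}

Write $F^y=F_{t_y}(v_y)$. By Lemma \ref{fronts}(c), the tame vertices of $F^y$ have $p\le y+o(\delta)$. By (a), $|\{p\le y\}|\le y+o(\delta)$. So $F^y$ and $\{p\le y\}$ differ in $o(\delta)$ vertices. Let $T$ be the set of tame $v$ that lie in $F^y$ for some $y\le p(v)+o(\delta)$. In the continuous case we let $y$ range over a grid whose spacing is $o(\delta)$ but much larger than the preceding errors. Then each window has $o(\delta)$ vertices outside $T$. If $u\in T$ and $z\in B_t(u)\cap T$, then (c), (\ref{ontime}) and the steadiness of $v_y$ give the upper bound in (P3). The lower bound holds because $u$ is tame.

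Now redefine $p$ outside $T$. For tame $v\notin T$, let $p(v)+\delta'$ be the maximum of $p$ on $N^+(v)\cap T$. This changes $p(v)$ by $O(\delta)$. For $v$ that is not tame, let $p(v)+\delta'$ be the maximum of $p$ on its tame out-neighbors. Each maximum ignores only $o(\delta)$ out-neighbors, so (P1)--(P3) follow. The blocks in Lemma \ref{steady} give (P5).

It remains to prove (P4). By Lemma \ref{fronts}(d) for $F^y$, if $B_t(v)$ covers $y$, then $B_{t+i}(v)$ covers $y+i\delta'$ for $i<k^{0.1}$. First let $v\in T$. By Lemma \ref{ball}, $v$ reaches within $\sqrt k$ steps a vertex with $o(\delta)$ out-neighbors in the front $F^y$ that witnesses $v\in T$. So $B_{\sqrt k+1}(v)$ covers $p(v)$. When $F_t(v)$ is slow, (b) shows that $B_t(v)$ covers each $y\in\Pi$ with $|F_t(v)|-K\delta/3\le y\le|F_t(v)|-\delta'+o(\delta)$. Slow fronts occur at intervals of $O(1/\xi)$. Together with (\ref{ontime}), this gives (P4) for $v\in T$.

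Any other $v$ reaches, in $i\le2$ steps, a vertex of $T$ with position $p(v)+i\delta'$. This handles $y\ge p(v)+2\delta'$. Among the out-neighbors used to define $p(v)$, there may be one with $p\le p(v)$. If so, its position is at least $p(v)-(j+O(1))\delta$ by (P3), and we apply (P4) to it, treating tame $v$ first. If not, then $N^+(v)$ covers $p(v)$, and we use Lemma \ref{fronts}(d). This handles the remaining $y$.
\end{proof}

\section{Counting Pairs}\label{s:count}

In this section we prove the three theorems of the introduction. The count must now be exact, so each error will be charged to the vertices that cause it.

Fix a constant $\sigma>0$ that is sufficiently small in terms of $\varepsilon_1$ and, in the discrete case, $r$. The letter $\zeta$ denotes a power of $\omega$ with a positive exponent so small that $\zeta\delta$ dominates all earlier errors. The {\em level} of a vertex is its distance from $T$.

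Call $z$ {\em reckless} if it has an out-neighbor with $p<p(z)-\delta'-10\sigma\delta$. In the discrete case, also call $z$ reckless if all but $\delta/k$ vertices of $T$ in class $p(z)-\delta'$ are out-neighbors of $z$.

Call $u\in T$ {\em sound} if $B_{\ell/2}(u)$ contains no vertex with $p<p(u)-\zeta\delta$ and, in the discrete case, misses more than $\delta/k$ vertices of $T$ in class $p(u)$. By (P4) and Lemma \ref{tour}, all but $o(\delta)$ vertices in each window are sound.

\begin{lemma}\label{few}
For some $t_1=o(k)$, all but $o(\delta)$ vertices of $G$ have level at most $t_1+1$ and are not reckless.
\end{lemma}
\begin{proof}
Let $u\in T$ and $t_0\le t<0.55k$. Put $S=B_t(u)$ and $y=p(u)+t\delta'$. By (P3) and (P4), $S$ has $p\le y+o(\delta)$ and contains sound vertices with $p=y+o(\delta)$. We claim that one of them reaches, within $t_1$ steps, a vertex of $S$ with at most $(m+o(\delta))/k$ out-neighbors in $S$.

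In the continuous case, the ball inside $S$ around such a sound vertex has size $o(\delta)$, and Lemma \ref{ball} applies for a suitable $t_1=o(k)$. In the discrete case, take the ball inside $S$ around all sound vertices of class $y$. It stays in that class and gains only $o(\delta)$ vertices, so one of its first $t_1$ distance levels has size $o(\delta/k)$. Apply Theorem \ref{shen} to the earlier levels.

The vertex in the claim has $\delta'-o(\delta/k)$ out-neighbors outside $S$. They have $y-o(\delta)\le p\le y+\delta'+o(\delta)$, and by soundness they are not reckless. Summing over $t$ accounts for all but $o(\delta)$ vertices on more than half of the circle. Two choices of $u$ finish the proof.
\end{proof}

We now clean the digraph. Let $z_i$ count the vertices of level $i$, and $z_{\ge i}$ those of level at least $i$. There is an $i$ with $t_1+2\le i\le t_1+2+\log^2k$ such that
\[
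50z_i\le z_{\ge i}+N/k^3,\qquad\text{where }N=z_{\ge t_1+2}-z_{\ge i}.
\]
Indeed, as long as this fails, $z_{\ge i}$ shrinks by a factor $0.98$ at each step.

Delete the reckless vertices and the vertices of level at least $i$. Their number $q$ is $o(\delta)$. For each $z$ of level $i$, increase by $2/\delta$ the weight of every remaining vertex with $|p-p(z)|\le4\delta$. Call the result $G^*$. The added weight is at most $20z_i$, so (\ref{delete}) gives
\begin{equation}\label{clean}
\Gamma(G)\ge\Gamma(G^*)+0.8k\delta q-\delta N/k^2 .
\end{equation}

Blow up to remove the weights, rescaling all parameters. From now on $n=|V(G^*)|$, and we adjust $p,m,\delta'$ in proportion. Properties (P1)--(P5) persist. Balls are still taken in $G$, with the same weights, while cuts are subsets of the unrolled $G^*$. Enlarge $t_0=o(k)$ so that it is at least $10i$ and (P4) holds for $t\ge t_0$ at all levels up to $i+1$.

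An edge from $v\in G^*$ to a deleted vertex $z$ is {\em long} if $p(z)>p(v)+\delta'+2\sigma\delta$. Call $v$ {\em lost} if, within two steps, it reaches a vertex with $p<p(v)-8\sigma\delta$. In the discrete case, also call $v$ lost if, before the weighting, it reached within two steps all but $\delta/k$ vertices of $T$ in its own class.

Suppose $v$ is not lost. A deleted out-neighbor $z$ of $v$ is then either the end of a long edge, or has level $i$ and $|p(z)-p(v)|\le2\delta$. In the second case the added weight replaces $z$. So the out-degree of $v$ in $G^*$, plus its number of long edges, is at least $\delta$.

Next we order the vertices. Put
\[
A_v=\{p\le p(v)+\delta/2\}\cup N^+_{G^*}(v),
\]
and let $\alpha(v)$ be $|A_v|$ plus the number of long edges at $v$. By (P1) and (P2), $\alpha(v)\le p(v)+\delta+o(\delta)$. Call $v$ {\em backward} if it has an out-neighbor in $G^*$ with $p<p(v)-\delta/2$. Backward vertices are not sound. Define
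\[
D(v)=\begin{cases}p(v)+\delta-20\sigma\delta&\text{if $v$ is backward,}\\ \max(\alpha(v),\,p(v)+\delta-\sigma\delta)&\text{otherwise.}\end{cases}
\]
Number the vertices so that $D$ is non-decreasing, and identify each vertex with its number.

\begin{lemma}\label{spikes}
For every $x$ we have $D(x)\ge x+\delta'-o(\delta/k)$, and hence $x\le p(x)+o(\delta)$. There is a family of spikes with $g(x)\le D(\lceil x\rceil)$ and $Q=O(n\delta)$, such that at least $c_k\sum h_c^2$ ordered non-adjacent pairs $(v,z)$ have $|p(v)-p(z)|\le25\sigma\delta$.

In the discrete case, every spike has $kh_c\le1.02m$ and $x_c\in[y-20\sigma\delta,\,y+o(\delta)]$ for some $y\in\Pi$. For each $y$, at most one of these spikes has $kh_c\ge m/10$.
\end{lemma}
\begin{proof}
Call $x$ a {\em dip} if $D(x)<x+\delta$. For a dip $x$, every $v\le x$ has $p(v)<x+20\sigma\delta$, and $p(v)<x+\sigma\delta$ unless $v$ is backward. Let $P$ be the subgraph induced on $\{v\le x:p(v)>x-5\sigma\delta\}$. It has $M\ge4\sigma\delta$ vertices. In the discrete case it lies in one class.

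Declare $v\in P$ an exit if it is lost, or backward, or has an out-neighbor $z\le x$ outside $P$. An exit reaches in two steps either a vertex with $p\le x-5\sigma\delta$, or all but $o(\delta)$ vertices of its class. By (P3) and (P4), the hypothesis of Theorem \ref{low} on exits holds.

For a non-exit $v$, the cut $A_v$ contains every $z\le x$. So $v$ has at least $x+\delta-D(v)$ out-neighbors in $P$. Consequently
\begin{equation}\label{degs}
d_j\ge x+\delta-D(x-j)\qquad\text{for all }j.
\end{equation}

In the discrete case, $kd_0\le m+o(\delta)$ by Theorem \ref{low}(iii). In the continuous case, sound vertices have $D=p+\delta+o(\delta)$. So $P$ has a sound vertex with $p=x+o(\delta)$, and its ball of radius $\ell/4$ inside $P$ has size $o(\delta)$ and contains no exit. Then $kd_0=o(\delta)$ by Lemma \ref{ball}. This proves the first assertion.

Apply Theorem \ref{low} at a dip $x$, and take the spike $(x,h)$. By (\ref{degs}), the required bound on $g$ holds on $(x-R,x]$. Continue from the largest dip $x'\le x-R$. A vertex $v\in W$ has $D(v)\ge x+\delta-R>D(x')$, so the sets $W$ are disjoint. Theorem \ref{low}(ii) gives the non-adjacent pairs, and (\ref{crude}) then gives $Q=O(n\delta)$.

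The procedure is deterministic modulo $n$, so it is eventually periodic, with period a multiple of $n$. We use its periodic part, and understand all sums below as averages per $n$ vertices.

In the discrete case, every spike of a class except the leftmost has $R\le21\sigma\delta$. The remaining assertions follow from Theorem \ref{low}(iii).
\end{proof}

Let $\mathrm{top}(v)=\max A_v$. Call $v$ {\em plain} if $\alpha(v)\ge p(v)+\delta-\sigma\delta/2$. For plain $v$, put
\[
A'_v=A_v\cup\{z:z\le\min(\mathrm{top}(v),\,p(v)+\delta+\zeta\delta)\},
\]
and let $X_1(v)$ be $|A'_v|$ plus the number of long edges at $v$. For other $v$, let $A'_v$ be $A_v$ together with the backward vertices that have $p\le p(v)+2\delta$, and put
\[
X_1(v)=p(v)+\delta-\sigma\delta/4\ge|A'_v|+\sigma\delta/5 .
\]
In both cases $D(v)\le X_1(v)\le p(v)+\delta+o(\delta)$. Let $X_{t+1}=g\circ X_t$.

The two ends of an edge $vz$ of $G^*$ are mutual in the family $(A'_v)$. This is clear unless $v$ is backward and $z$ is plain. In that case, since $v$ is not reckless,
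\[
v\le p(v)-20\sigma\delta+o(\delta)\le p(z)+\delta-9\sigma\delta\le\mathrm{top}(z).
\]
The pairs in Lemma \ref{spikes} are mutual too. Call a mutual non-edge {\em free} if its ends differ by more than $25\sigma\delta$ in position. Let $S_1$ be the number of free pairs plus $\sigma\delta/5$ times the number of non-plain vertices. Put $e=e(G^*)-n\delta$. Lemma \ref{pairs}(a) gives $U_1\ge e+c_kQ/k^2+S_1$. So in Theorem \ref{dyn},
\begin{equation}\label{E0}
E\ge E_0+S_1,\qquad\text{where }E_0=e-\theta Q/k^2 .
\end{equation}

Let $\lambda(v)$ be the least $t\le0.54k$ such that $B_t(v)$ contains a vertex of level at most $i$ with $p\ge p(v)+t\delta'+\sigma\delta/8$. If there is such a $t$, call $v$ a {\em leader}. Otherwise put $\lambda(v)=\infty$. By (P3), no vertex of $T$ is a leader. Let $L_t$ be the number of plain vertices with $\lambda\le t$.

\begin{lemma}\label{greedy}
Let $v$ be plain, and put $y_0=v$ and $y_{t+1}=\mathrm{top}(y_t)$. If $1\le t\le0.54k$ and $t<\lambda(v)$, then $y_0,\dots,y_t$ is a directed walk, and
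\[
\max\big(X_t(v),\ \alpha(v)+(t-1)\delta'-o(\delta)\big)\le y_t .
\]
If $t\ge2$, then $|A_{y_{t-1}}|=D(y_{t-1})\ge X_t(v)$. In the discrete case, $y_t\le p(v)+t\delta'+o(\delta)$.
\end{lemma}
\begin{proof}
Since $\lambda(v)>1$, the vertex $v$ has no long edges. So $y_1\ge X_1(v)\ge\alpha(v)$.

Let $t\ge2$, assume the result for $t-1$, and put $y=y_{t-1}$. By induction and Lemma \ref{spikes},
\[
D(y)\ge p(v)+t\delta'-\sigma\delta/2-o(\delta),\qquad\text{while}\qquad p(y)<p(v)+(t-1)\delta'+\sigma\delta/8 .
\]
So $D(y)>p(y)+\delta-\sigma\delta$, which means that $D(y)=\alpha(y)$. Also $p(y)\ge D(y)-\delta-o(\delta)$, so a long edge at $y$ would give $\lambda(v)\le t$. Hence $y_t\ge|A_y|=D(y)\ge X_t(v)$.

For every $t\ge1$ we now have $D(y_t)\ge p(y_{t-1})+2\delta-\sigma\delta$. Thus $p(y_t)>p(y_{t-1})+\delta/2$, and so $y_t$ is an out-neighbor of $y_{t-1}$. The last assertion follows from $y_t\le p(y_t)+o(\delta)$.
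\end{proof}

\begin{lemma}\label{count}
Let $a+b=k$ and $k/2\le b\le0.53k$. Then
\[
U_a+U_b\le n(n-k\delta)-0.4mL_{b-t_0}+o(\delta)L_b+o(S_1).
\]
\end{lemma}
\begin{proof}
For $t\in\{a,b\}$ we define cuts $F^*_t(v)$. If $v$ is plain and $\lambda(v)>t$, let $F^*_t(v)=A_{y_{t-1}}$. Its size is at least $X_t(v)$. Otherwise let
\[
F^*_t(v)=\{p\le p(v)+t\delta'-\delta/3\}\cup\big(B_t(v)\cap\{p\le p(v)+t\delta'+m\}\big).
\]
In both cases, members of $F^*_t(v)$ have $p\le p(v)+t\delta'+m+\sigma\delta/8$. Those with $p>p(v)+t\delta'-\delta/3$ lie in $B_t(v)$. Since $n=k\delta'+m$, a conflict between $F^*_a$ and $F^*_b$ would give a closed walk of length at most $k$. So there are no conflicts. By Lemma \ref{pairs}(b), it remains to compare $|F^*_t(v)|$ with $X_t(v)$ for the cuts of the second kind.

By (P4), such a cut has size at least $p(v)+t\delta'-o(\delta)$. If $\lambda(v)\le t-t_0$, then (P4) for a vertex witnessing $\lambda(v)$ adds $m$ to this bound. On the other hand,
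\[
X_t(v)\le p(v)+t\delta+o(\delta)\le p(v)+t\delta'+0.53m+o(\delta).
\]
This settles the continuous case. In the discrete case it gives a gain of $0.4m$ when $\lambda(v)\le t-t_0$.

For the remaining vertices in the discrete case, we show that $X_t(v)\le p(v)+t\delta'+o(\delta)$. If $v$ is plain, apply Lemma \ref{greedy} at time $t-t_0$, and use $g(x)\le x+\delta$ afterwards. If $v$ is not plain, (P5) gives $s\le t_0$ and a vertex $u\in T$ of $G^*$ in class $p(v)-s\delta'$ with $\alpha(u)=p(u)+\delta+o(\delta)$. The walk from $u$ in Lemma \ref{greedy} has $y_{s+1}\ge X_1(v)$. By monotonicity, $X_t(v)\le y_{s+t}\le p(v)+t\delta'+o(\delta)$.
\end{proof}

Call a vertex of $G^*$ {\em shy} if it is a leader or has level at least $2$. Let $N'$ be the number of shy vertices, so that $N\le N'+q$ and $L_b\le N'$. Each window has $o(\delta)$ shy vertices. By (P3), a shy vertex $z$ has no in-neighbor $u\in T$ with $p(u)\le p(z)-\delta'+\sigma\delta/16$. Put
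\[
S=S_1+\frac1k\sum_{t<a}I_t+0.4mL_{b-t_0}+0.1k\delta q .
\]

\begin{lemma}\label{shy}
There is a constant $c>0$ such that $S\ge c\delta N'$ in the continuous case, and $S\ge c\delta N'/k$ in the discrete case.
\end{lemma}
\begin{proof}
Let $z$ be shy, and consider first the continuous case. A sound vertex $u$ is plain, with $\mathrm{top}(u)\ge p(u)+\delta-o(\delta)$. If $z$ is not backward, it forms a free pair with every sound $u$ for which $p(u)-p(z)+\delta'$ lies in $[\sigma\delta/32,\sigma\delta/16]$. If $z$ is backward, the same holds for the interval $[-19\sigma\delta,-11\sigma\delta]$, because $z$ is not reckless.

In the discrete case, consider the vertices $u\in T$ of class $p(z)-\delta'$ that are not adjacent to $z$. There are at least $\delta/k$ of them, and $m-o(\delta)$ of them if $z$ is not backward. If $u$ is deleted or not plain, it contributes at least $\sigma\delta/5$ to $S$. This is enough to give one unit to each shy vertex in the class of $z$. If $u$ is plain and $z\le\mathrm{top}(u)$, then $u,z$ is a free pair. These cases cover every $u$ when $z$ is backward.

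A shy vertex that is not plain, or that has $\lambda(z)\le k/10$, contributes at least $\sigma\delta/5$ by itself. So we may assume that $z$ is plain, that $\lambda(z)>k/10$, and that $m/3$ of the vertices $u$ are plain with
\[
p(z)-\sigma\delta\le X_1(u)\le\mathrm{top}(u)<z .
\]
By Lemma \ref{greedy}, $g^t(z)\le p(z)+t\delta'+o(\delta)$ for $t\le k/10$. Since $z\ge p(z)-\sigma\delta$, there is $t=t(z)<k/10$ with $\varphi(g^t(z))\ge m/(2k)$. Let $(x_c,h_c)$ be the spike responsible.

By Lemma \ref{spikes}, $x_c\le p(z)+t\delta'+o(\delta)$, and $X_{t+1}(u)\ge p(z)+t\delta'-m/20$. So at $X_{t+1}(u)$ this spike exceeds $m/(10k)$, and no other spike does. The map $g$ shrinks distances by a factor no smaller than $1-3/k$. The depth of $X_{t+1}(u)$ is therefore at least
\[
g^t(z)-X_{t+1}(u)\ge(z-X_1(u))/2 .
\]
For fixed $u$ and $t$, this depth is at least half the number of such vertices $z$ with $t(z)=t$. So each such $z$ contributes at least $m/6$ to $\sum_{t<a}I_t$.
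\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
In the continuous case, take $b=\lceil k/2\rceil$. In the discrete case, choose $b\in[k/2,0.53k]$ with $L_b\le2L_{b-t_0}+N'/k^2$. Such a $b$ exists, since otherwise $L_b$ would double $0.03k/t_0$ times starting from $N'/k^2$, and $k/t_0$ is at least a positive power of $k$.

By Lemma \ref{shy}, the error terms in Lemma \ref{count} are $o(S)$ in both cases, and so is $\delta N/k^2$. Put
\[
\Delta=n-k\delta,\qquad s=(1-1/k)n\Delta-E_0+0.2k\delta q .
\]
Combine Theorem \ref{dyn}, (\ref{E0}) and Lemma \ref{count}. Since $Q$ and $|E_0|$ are $O(n\delta)$, we obtain, for a constant $c>0$,
\begin{equation}\label{slack}
s\ge c\,\frac{(E_0)_+^2}{n\delta}+\frac{\delta N}{k^2}\ge0 .
\end{equation}
We also have the identity
\[
\Gamma(G^*)=n^2-2n\delta-2e=k(k-2)\delta^2+2(1-1/k)n\Delta-(1-2/k)\Delta^2-2e .
\]
With (\ref{clean}) and (\ref{slack}), it gives
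\[
\Gamma(G)\ge k(k-2)\delta^2+s+0.4k\delta q-2\theta Q/k^2-\Delta^2 .
\]

It remains to absorb $\Delta^2$. We have $n|\Delta|=O(s+k\delta q+|E_0|)$, and each of these terms is $O(n\delta)$. Every vertex of $G^*$ had out-degree at least $\delta$ before the deletions, so $e\ge-nq$ and $-E_0\le nq+\theta Q/k^2$. Using (\ref{slack}) for the positive part of $E_0$, we get
\[
\Delta^2=O(1/k)\,\big(s+k\delta q+\theta Q/k^2\big).
\]
Since $Q=O(k\delta^2)$, it follows that
\[
\Gamma(G)\ge k(k-2)\delta^2-3\theta Q/k^2=\big(k(k-2)-O(\theta/k)\big)\delta^2 .
\]
For large $k$ this contradicts (\ref{choice}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{nonedges}]
Apply Theorem \ref{low} with $P=G$ and no exits. By (i), $h\ge\delta$. So (ii) and Theorem \ref{local} give $\Gamma(G)\ge k(k-2)\delta^2$ for every $k$-free digraph with minimum out-degree $\delta$.

The $j$-th lexicographic power of $G$ is $k$-free and has minimum out-degree $\delta(n^j-1)/(n-1)$. Its value of $\Gamma$ is
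\[
2\gamma(G)\,n^{j-1}\frac{n^j-1}{n-1}+n^j .
\]
Apply the inequality to this power, divide by $n^{2j}$, and let $j\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $\delta\ge1$. Since $2\gamma(G)\le n(n-1-2\delta)$, Theorem \ref{nonedges} gives $(n-1)(n-1-2\delta)\ge k(k-2)\delta^2$. Hence $n-1\ge k\delta$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BCW} M. Behzad, G. Chartrand and C. E. Wall, On minimal regular digraphs with given girth, {\em Fund. Math.} 69 (1970), 227--231.
\bibitem{Bondy} J. A. Bondy, Counting subgraphs: a new approach to the Caccetta--H\"aggkvist conjecture, {\em Discrete Math.} 165/166 (1997), 71--80.
\bibitem{BCCT} R. Bourneuf, P. Charbit, S. Coulomb and S. Thomass\'e, A short proof of Seymour's Second Neighborhood Conjecture, arXiv:2611.32872 (2026).
\bibitem{CH} L. Caccetta and R. H\"aggkvist, On minimal digraphs with given girth, {\em Congr. Numer.} 21 (1978), 181--187.
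\bibitem{CS} V. Chv\'atal and E. Szemer\'edi, Short cycles in directed graphs, {\em J. Combin. Theory Ser. B} 35 (1983), 323--327.
\bibitem{Ham} Y. O. Hamidoune, An application of connectivity theory in graphs to factorizations of elements in groups, {\em European J. Combin.} 2 (1981), 349--355.
\bibitem{HKN} J. Hladk\'y, D. Kr\'al' and S. Norin, Counting flags in triangle-free digraphs, {\em Combinatorica} 37 (2017), 49--76.
\bibitem{Nish} T. Nishimura, Short cycles in digraphs, {\em Discrete Math.} 72 (1988), 295--298.
\bibitem{OAI} OpenAI, A proof of Seymour's second-neighborhood conjecture, preprint (2026), github.com/openai/math.
\bibitem{Raz} A. A. Razborov, On the Caccetta--H\"aggkvist conjecture with forbidden subgraphs, {\em J. Graph Theory} 74 (2013), 236--248.
\bibitem{SS} P. Seymour and B. D. Sullivan, Counting paths in digraphs, {\em European J. Combin.} 31 (2010), 961--975.
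\bibitem{Shen00} J. Shen, On the girth of digraphs, {\em Discrete Math.} 211 (2000), 167--181.
\bibitem{Shen02} J. Shen, On the Caccetta--H\"aggkvist conjecture, {\em Graphs Combin.} 18 (2002), 645--654.
\bibitem{Sul} B. D. Sullivan, A summary of results and problems related to the Caccetta--H\"aggkvist conjecture, arXiv:math/0605646 (2006).
\end{thebibliography}
\end{document}
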